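# Non-Perturbative Derivation of the Droplet Cut from the Transfer Matrix of the Two-Dimensional Ising Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Droplet theory predicts that the free energy of the ordered two-dimensional Ising model, continued around $H=0$, has a cut with discontinuity of order $\exp(-A/|H|)$. Existing transfer-matrix derivations are perturbative and keep only one-droplet states. We prove the prediction for the full transfer matrix of a cylinder whose circumference is any fixed multiple, greater than one, of the critical droplet width. The proof covers all $0<T<T_c$ and all anisotropies. We construct the analytic continuation and show that its integral around a segment of the cut is $\exp[-(A+o(1))/|H|]$, with exactly the droplet value of $A$. For circumferences between one and two critical widths, we show that the cut is a row of pairs of square-root branch points. Every pair belongs to an avoided level crossing with gap $\exp[-(A+o(1))/2|H|]$. We also find the mean spacing of the pairs in $H^{-1}$.

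## 1. Introduction

According to droplet theory [1–4], the free energy per site of the two-dimensional Ising model below $T_c$ can be continued from $H>0$ through complex fields to the negative axis. There it should have the imaginary part

$$\operatorname{Im}F(-|H|+i0)\simeq B|H|\exp(-A/|H|),\tag{1}$$

where $A/|H|$ is the reduced free energy of the critical Wulff droplet.

Newman and Schulman [5] proposed to describe metastability by continuing transfer-matrix eigenvalues. Privman and Schulman [6] studied Ising strips numerically and related the cut to near-degeneracies of these eigenvalues and the accompanying branch points. Günther, Rikvold and Novotny [7] confirmed (1) numerically and observed oscillations in $H^{-1}$.

Rutkevich [8] derived (1) from the transfer matrix for all $T<T_c$. He obtained the Wulff value of $A$, the amplitude $B=\pi M/18$, where $M$ is the spontaneous magnetization, and the period of the oscillations. His calculation discards states with more than two kinks, treats an exponentially small matrix element to first order in $H$, and gives the droplet levels a phenomenological width. Field theory gives $B=M/2\pi$ instead [9, 10]. Recent work on the related quantum chain [11–13] uses approximate bubble theories and numerical calculations.

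The rigorous results known to us do not reach the cut. Isakov [14] proved at low temperature that $F$ is singular at $H=0$; see also [15]. Schonmann and Shlosman [16] showed that the Wulff droplet determines the relaxation time of Glauber dynamics. Luo and Tian [17] showed that droplets dominate the formal low-temperature series in an opposing field.

In this paper we remove all three approximations of [8]. We take the circumference $N\to\infty$ with $N|H|$ fixed, but as large as we please. In this limit we prove that the continuation exists and that the weight of its cut obeys upper and lower bounds with the same exponent $A$. Where only one critical droplet fits around the cylinder, we also determine the singularities that form the cut. We do not determine $B$.

## 2. Transfer matrix and main results

Put $K_i=\beta J_i>0$, $h=\beta H$, $e^{-2K_1^*}=\tanh K_1$ and $S=\sum_{n=1}^N\sigma_n^3$. With periodic boundary conditions the transfer matrix is

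$$\hat T=e^{hS/2}\hat T_0e^{hS/2},\qquad \hat T_0=\hat T_2^{1/2}\hat T_1\hat T_2^{1/2},$$

$$\hat T_1=(2\sinh2K_1)^{N/2}e^{K_1^*\sum\sigma^1_n},\qquad \hat T_2=e^{K_2\sum\sigma_n^3\sigma_{n+1}^3}.$$

For $H>0$ its largest eigenvalue is $e^{-\beta NF_N(H)}$. The zero-field excitation spectrum is given by

$$\cosh\omega(\theta)=\cosh2K_1^*\cosh2K_2-\sinh2K_1^*\sinh2K_2\cos\theta .\tag{2}$$

Let $z_1=\tanh K_1^*/\tanh K_2$ and $\kappa_0=-\ln z_1$. The condition $T<T_c$ means $\kappa_0>0$. In the strip $|\operatorname{Im}\theta|<\kappa_0$ the right side of (2) has real part greater than 1. Hence $\omega$ is analytic there, with $\operatorname{Re}\omega>0$ and $|\operatorname{Im}\omega|<\pi/2$. The function $\omega(ik)$ decreases to zero as $k$ increases from $0$ to $\kappa_0$. Define

$$f(\theta)=2\int_0^\theta\omega(\theta')\,d\theta',\qquad A=\frac{|f(i\kappa_0)|}{\beta M},\qquad x=-2\beta MNH,\qquad x_c=2\omega(0).$$

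This $A$ is the Wulff constant, as shown in [8]. The ratio $x/x_c$ is the circumference divided by the width of the critical droplet.

**Theorem 1.** *Let $0<T<T_c$. Fix $x_c<x'<x''$ and $\varepsilon>0$.*

*(a) Let $\mathcal D=\{|\operatorname{Im}x|<2\pi\}\setminus(\{0\}\cup[x_c,\infty))$. On every compact subset of $\mathcal D$, for large $N$, the function $F_N$ has a single-valued analytic continuation from $x<0$.*

*(b) For large $N$ the continuation extends to*

$$x'\le\operatorname{Re}x\le x'',\qquad \exp\Big[-\frac{A-\varepsilon}{2|\operatorname{Re}H|}\Big]\le|\operatorname{Im}x|\le1 .$$

*Its two halves join analytically along every vertical line with $\operatorname{Re}x\in[x',x'']\setminus E_N$, where $E_N$ has measure at most $\varepsilon$.*

*(c) Let $x_\pm\in[x',x'']\setminus E_N$ with $x_+-x_-\ge\varepsilon$, and let $H_+$ be the field corresponding to $x_+$. For large $N$, the counterclockwise integral over the rectangle with corners $x_-\pm i$, $x_+\pm i$ satisfies*

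$$e^{-(A+\varepsilon)/|H_+|}\le\frac i2\oint F_N\,dH\le e^{-(A-\varepsilon)/|H_+|}.\tag{3}$$

For a function with an ordinary cut, $\frac i2\oint F\,dH=\int\operatorname{Im}F(H+i0)\,dH$. Thus (3) is the integrated form of (1), with the predicted sign and exponent.

**Theorem 2.** *Suppose in addition that $x''<2x_c$. For large $N$, the only singularities of the continuation in $x'\le\operatorname{Re}x\le x''$, $|\operatorname{Im}x|\le1$ are conjugate pairs of square-root branch points. The continuation is single-valued once each pair is joined by a cut.*

*Each pair belongs to an avoided crossing of two zero-momentum eigenvalues of $\hat T$, at a field $H_j$. Let $\Delta_j$ be their minimal relative gap, and let $\pm\delta_j$ be the values of $\operatorname{Im}x$ at the branch points. Uniformly in $j$,*

$$\Delta_j=\exp\Big[-\frac{A+o(1)}{2|H_j|}\Big],\qquad \delta_j=\exp\Big[-\frac{A+o(1)}{2|H_j|}\Big].\tag{4}$$

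*The number of pairs is $N[\nu(x'')-\nu(x')]+o(N)$, where*

$$\nu(x)=\frac1\pi\int_0^\pi\Big(1-\frac{2\omega(\theta)}x\Big)_+d\theta .\tag{5}$$

Below, $c$ and $C$ are positive constants independent of $N$, and we pass to subsequences when convenient.

### 2.1 Kink representation

Let $\ell$ be the number of minus spins, $P_r$ the projector on $\ell=r$, and $\mathcal N$ the number of kinks (unequal neighboring spins). Let $|\pm\rangle$ be the uniform states, and let $X_{n,r}$ flip the spins $n+1,\dots,n+r$. For $0<r<N$ put

$$\Gamma_{n,r}=X_{n,r}\sigma^3_n\sigma^3_{n+r},\qquad \mathcal G_r=N^{-1/2}\sum_n\Gamma_{n,r},\qquad |r\rangle=\mathcal G_r|+\rangle ,$$

and put $\mathcal G_0=1$. The $|r\rangle$ are the zero-momentum two-kink states. We use the submultiplicative norm

$$\|O\|_k=\sum_de^{k|d|}\max_r\|P_{r+d}OP_r\|,$$

which dominates $\|e^{\pm k\ell}Oe^{\mp k\ell}\|$. The following lemma is proved in the Appendix.

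**Lemma 1.** *There are a number $\Lambda_N>0$ and translation-invariant operators $U$ and $\mathcal H$, with $U$ unitary and $\mathcal H$ Hermitian, such that $\mathcal H$ conserves $\mathcal N$ and annihilates $|\pm\rangle$. Put*

$$\mathcal T(x)=\Lambda_N^{-1}e^{x/2}U^\dagger\hat TU,\qquad \mathcal T^0(x)=e^{x\ell/N}e^{-\mathcal H}.$$

*For every $0\le k<\kappa_0$:*

1. *$\|\mathcal T\|_k\le C$ and $\|\mathcal T-\mathcal T^0\|_k\to0$, uniformly for bounded complex $x$.*
2. *On states with $j$ kinks, $\|e^{\pm k\ell}e^{-\mathcal H}e^{\mp k\ell}\|\le e^{-j\omega(ik)}$.*
3. *On states $\sum y(r)|r\rangle$, with $y$ extended to an odd $2N$-periodic sequence, $\mathcal H$ is the convolution with symbol $2\omega(\theta)$.*
4. *$U$ commutes with $\Gamma_{n,r}$. Also $\|U^\dagger\sigma_n^3U\|_k\le C$ and $\|\mathcal G_rP_s\|\le C(s+1)$.*

The error $\mathcal T-\mathcal T^0$ is far larger than the tunneling amplitude, and $\mathcal T^0$ does not couple $|+\rangle$ to any other state. We shall therefore use $\mathcal T^0$ mainly to find ratios of neighboring components of vectors, for which a relative error $o(1)$ is harmless.

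### 2.2 Continuation away from the cut

Suppose that unit vectors $\psi\perp|\pm\rangle$ satisfy $(\mathcal T^0-1)\psi\to0$ along a convergent sequence of values of $x$. Let $\rho$ lie in the support of a limiting distribution of $\ell/N$ in these states. Smooth functions of $\ell/N$ commute with $e^{-\mathcal H}$ up to $O(1/N)$, so we can localize $\psi$ near $\rho$. Since $0\le e^{-\mathcal H}\le e^{-x_c}$ on such vectors, the limiting $x$ obeys

$$e^{-x\rho}\in(0,e^{-x_c}].\tag{6}$$

For $x\in\mathcal D$ this is impossible, and the eigenvalue $e^x$ of $|-\rangle$ differs from 1. So on compact subsets of $\mathcal D$, the operator $\mathcal T^0-1$ has a uniformly bounded inverse on $|+\rangle^\perp$. Hence $\mathcal T$ has exactly one eigenvalue $\lambda(x)$ near 1. It is simple and analytic, and for $x<0$ it is the largest eigenvalue. This proves Theorem 1(a), with

$$F_N=-(\beta N)^{-1}\big[\ln\Lambda_N-x/2+\ln\lambda(x)\big].\tag{7}$$

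## 3. Wave functions under the barrier

The upper bounds in this section use exponential weights in the manner of Combes and Thomas [18] and Agmon [19]. The main work is to obtain matching lower bounds.

We work at zero momentum. Let real $x\to x_0>x_c$ and $\lambda\to1$ as $N\to\infty$. Put $\rho_c=x_c/x_0$ and define $\kappa(\rho)$ by

$$2\omega(i\kappa(\rho))=x_0\rho\quad(0\le\rho\le\rho_c),\qquad \kappa(\rho)=0\quad(\rho>\rho_c).$$

Let $W(\rho)=\int_0^\rho\kappa$ and $W_c=W(\rho_c)$. Integration by parts gives

$$W_c=|f(i\kappa_0)|/x_0,\qquad NW_c=\frac{A+o(1)}{2|H|}.\tag{8}$$

For a sequence of vectors $\psi$ write $a(r)=\|P_r\psi\|$ and $y(r)=\langle r|\psi\rangle$. We call $(\mathcal T-\lambda)\psi$ the *residual*.

### 3.1 Local form of the solutions

A sequence $r_N$ with $a(r_N)>0$ and $r_N/N\to\rho$ is called a *$k$-point*, $0\le k<\kappa_0$, if:

- $a(r_N+d)\le Ca(r_N)e^{k'|d|}$ for all $d$, with some $k'<\kappa_0$;
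- $\limsup a(r_N+d)/a(r_N)\le e^{k|d|}$ for each fixed $d$;
- $\|P_{r_N+d}(\mathcal T-\lambda)\psi\|=o(a(r_N))$ for each fixed $d$.

**Lemma 2.** *Let $r_N$ be a $k$-point.*

*(i) If $j\omega(ik)>x_0\rho$, then for fixed $d$ the part of $P_{r_N+d}\psi$ with at least $j$ kinks is $o(a(r_N))$.*

*(ii) If $\rho>0$ and $4\omega(ik)>x_0\rho$, then along a subsequence $y(r_N+d)/a(r_N)\to Y(d)$, where $|Y(0)|=1$ and*

$$Y(d+1)+Y(d-1)=2\cos\vartheta\;Y(d).\tag{9}$$

*Here $\cos\vartheta$ is the value of $\cos\theta$ given by (2) for $\omega=x_0\rho/2$.*

*Proof.* Normalize $a(r_N)=1$. For fixed $t$ and $d$, Lemma 1 and dominated convergence give

$$P_{r_N+d}\psi=e^{tx_0\rho}P_{r_N+d}\,e^{-t\mathcal H}\psi+o(1).\tag{10}$$

Choose $k''\in(k,\kappa_0)$ with $j\omega(ik'')>x_0\rho$. By Lemma 1(2), the upper limit of the norm in (i) is at most

$$e^{t[x_0\rho-j\omega(ik'')]}\sum_se^{-k''|d-s|+k|s|}.$$

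Letting $t\to\infty$ proves (i).

In (ii), the part with four or more kinks is negligible by (i). The component along $|-\rangle$, if it lies at bounded distance, is negligible by (10). Lemma 1(3) then gives $Y=\tau*Y$, where $\tau$ has symbol $e^{x_0\rho-2\omega(\theta)}$. With $E=x_0\rho/2$,

$$1-e^{2E-2\omega}=(\cosh\omega-\cosh E)\,\frac{2e^{E-\omega}\cosh\frac{\omega-E}2}{\sinh\frac{\omega+E}2}.$$

The fraction is analytic and has no zeros in $|\operatorname{Im}\theta|<\kappa_0$. The corresponding convolution is therefore invertible on sequences bounded by $Ce^{k|d|}$. Removing it leaves (9). ∎

The proof of (i) also applies to complex $x_0$, with $\operatorname{Re}x_0$ in the hypothesis. It applies as well to a truncation $P\mathcal TP$, where $P$ is a spectral projector of $\ell$.

Fix $0<\sigma<\rho^\sharp$ with $x_0\rho^\sharp\le2\omega(\pi)$ and $x_0\rho^\sharp<2x_c$. For small $\delta>0$ put

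$$\Psi_\sigma(\rho)=\int_\sigma^{\max(\rho,\sigma)}[\kappa(\rho')+\delta]\,d\rho'.$$

**Lemma 3.** *Let $r_N$ maximize $a(r)e^{-N\Psi_\sigma(r/N)}$, and let the residual be $o(a(r_N))$ at bounded distances from $r_N$. Then $r_N/N$ has no limit point in $(\sigma,\rho^\sharp]$.*

*Proof.* Such a limit point $\rho$ would give a $(\kappa(\rho)+\delta)$-point. Lemma 2(ii) would then give a nonzero solution of (9) with $|Y(d)|\le e^{(\kappa(\rho)+\delta)d}$ for $d\le0$. For $\rho<\rho_c$ the solutions are combinations of $e^{\pm\kappa(\rho)d}$, and for $\rho_c\le\rho\le\rho^\sharp$ we have $|\cos\vartheta|\le1$. In neither case does such a solution exist. ∎

**Lemma 4.** *Let $0<\rho_*<\rho_c$ and $r_*=\lfloor\rho_*N\rfloor$. Let $\Phi=\mathrm{const}\pm W$ near $\rho_*$, and let $|\Phi(\rho)-\Phi(\rho_*)|\le k'|\rho-\rho_*|$ on $[0,1]$ with $k'<\kappa_0$. Suppose that*

- *$a(r)\le e^{N\Phi(r/N)+o(N)}$ uniformly, with equality along some sequence $r/N\to\rho_*$;*
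- *the residual is exponentially smaller than $e^{N\Phi(\rho_*)}$.*

*Then $r_*$ is a $k$-point to which Lemma 2(ii) applies, and*

$$|y(r_*)|=e^{N\Phi(\rho_*)+o(N)},\qquad \frac{y(r_*+d)}{y(r_*)}\to e^{\pm\kappa(\rho_*)d}.\tag{11}$$

*Proof.* Put $p=\Phi'(\rho_*)$ and take $\delta$ small. Let $r_N$ maximize $a(r)e^{-p(r-r_*)-\delta|r-r_*|}$ over $r/N$ in a neighborhood of $\rho_*$ on which $|\Phi'-p|\le\delta/2$. The hypotheses give $r_N-r_*=o(N)$ and $a(r_N)=e^{N\Phi(\rho_*)+o(N)}$.

Inside the neighborhood, $a(r_N+d)\le a(r_N)e^{pd+\delta|d|}$. Outside it, the assumed upper bound gives $a(r_N+d)\le a(r_N)e^{k''|d|}$ for any $k''>k'$. So $r_N$ is a $(|p|+\delta)$-point, and (9) forces $Y(d)=Y(0)e^{pd}$.

If $r_N\ne r_*$, one step towards $r_*$ would multiply the maximized quantity by $e^{\delta}+o(1)$. Hence $r_N=r_*$. ∎

### 3.2 Droplet states

**Lemma 5.** *Let $1\le\|\psi\|\le2$ and $\langle+|\psi\rangle=0$, and let the residual have norm at most $e^{-\alpha N}$. Suppose that either $x_0<2x_c$, or $a(r)\ge N^{-C}$ along a sequence $r/N\to\rho_c$. Let $\rho_*\in(0,\rho_c)$ satisfy $W_c-W(\rho_*)<\alpha$. Then the conclusion of Lemma 4 holds with the upper sign and $\Phi(\rho_*)=W(\rho_*)-W_c$.*

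*Proof.* For small $\delta$ and large $N$ we claim that

$$a(r)\le\max\big\{e^{\delta N+(1-\delta)N[W(r/N)-W_c]},\;Ne^{-\alpha N}\big\}.$$

Otherwise let $r_N$ maximize the ratio of the two sides. Then $r_N\ge1$, and $\rho<\rho_c$ because $a\le2$. This is a $(1-\delta)\kappa(\rho)$-point, so Lemma 2(i) with $j=2$ gives the contradiction $a(r_N)=o(a(r_N))$. The upper bound required in Lemma 4 therefore holds with $\Phi=\max(W-W_c,-\alpha)$.

Next, $a(r)\ge N^{-C}$ along a sequence $r/N\to\rho^\sharp$, where $\rho^\sharp\ge\rho_c$ is admissible in Lemma 3. In the second case this is assumed. If $x_0<2x_c$, take the maximum of $a$. It is a $0$-point, so Lemma 2(i) gives $\rho^\sharp\ge\rho_c$. Lemma 2(ii) gives a bounded solution of (9), so $x_0\rho^\sharp\le2\omega(\pi)$.

Now let $r_N$ maximize $a(r)e^{-N\Psi_{\rho_*}(r/N)}$. Comparison with the sequence just found gives $\rho\le\rho^\sharp$ and

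$$a(r_N)\ge e^{-N[W_c-W(\rho_*)+\delta]-o(N)}.$$

For small $\delta$ the residual is negligible against this, so $\rho\le\rho_*$ by Lemma 3. The upper bound gives $W(\rho)\ge W(\rho_*)-\delta$. Letting $\delta\to0$ shows that the upper bound is attained at $\rho_*$, and Lemma 4 applies. ∎

### 3.3 False vacuum

Fix $0<\rho_1<\rho_c$ and let $P$ project on $\ell\le\rho_1N$. For $x$ in a small complex disc about $x_0$, Lemma 1 gives

$$P\mathcal TP=|+\rangle\langle+|\;\oplus\;(\text{an operator of norm}\le1-c)+o(1).\tag{12}$$

The same holds after conjugation by $e^{k\ell}$ with small $k$. So $P\mathcal TP$ has an isolated analytic eigenvalue $\mu(x)=1+o(1)$, with unit eigenvector $u=|+\rangle+o(1)$.

Given $\delta>0$, if the disc is small enough and $N$ is large, then

$$\|P_ru\|\le e^{-(1-\delta)NW(r/N)}.\tag{13}$$

Indeed, a maximal violation would occur at some $r_N\ge1$ and would be a $(1-\delta)\kappa(\rho)$-point. This contradicts Lemma 2(i) with $j=2$.

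The lower bound needs a different argument. At $\rho=0$ the decay rate reaches $\kappa_0$, where $\omega$ vanishes and nothing suppresses the states with many kinks. We cross this region using the positivity of the Boltzmann weights, through a discrete form of Kato's inequality.

**Lemma 6.** *Let $\rho_*>0$ be small enough, independently of $\rho_1\in[\rho_c/2,\rho_c)$. Then $u$ satisfies the conclusion of Lemma 4 with the lower sign and $\Phi=-W$.*

*Proof.* By (13), the residual $(\mathcal T-\mu)u=(1-P)\mathcal Tu$ is at most $e^{-NW(\rho_1)+o(N)}$. So we need only show that (13) is sharp at $\rho_*$. By the gap in (12), the vectors $u$ for different $\rho_1$ agree, up to a phase, within $e^{-NW(\rho_c/2)+o(N)}$. We may therefore take $\rho_1=\rho_c/2$ and $\rho_*<\rho_c/4$. The exponents $c$ below do not depend on $\rho_*$ and are locally uniform in $x_0$.

*Step 1: positivity.* Define $[\psi]$ by letting the spin components of $U[\psi]$ be the moduli of those of $U\psi$. We order vectors by these components. For real $x$, both $\mathcal T$ and $\tilde X_{n,r}=U^\dagger X_{n,r}U$ preserve the order. By Lemma 1(4), $[\Gamma_{n,r}\psi]=\tilde X_{n,r}[\psi]$.

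Let $g$ be the positive unit Perron vector of $\mathcal T(-1)$. At $x=-1$, the form (12) holds without truncation. Hence $|\langle+|g\rangle|\to1$ and $\|e^{k\ell}g\|\le C$ for small $k$. Telescoping gives

$$\|\mathcal T^tg-(P\mathcal TP)^tg\|\le C^te^{-k\rho_1N}.$$

Take $t$ to be a small multiple of $N$. By (12), a positive multiple $u_+$ of $\mathcal T^tg$ equals $u$, up to a phase and an error $O(e^{-cN})$. Flipping one spin changes an entry of $\hat T$ by a bounded factor, so

$$0\le\tilde X_{n,r}u_+\le e^{Cr}u_+ .\tag{14}$$

The same construction at $x=0$ shows that $[\,|+\rangle]$ equals $|+\rangle$, up to a phase and $O(e^{-cN})$.

*Step 2: an auxiliary solution.* Put $z=\mu+1/N$ and $\xi=(z-P\mathcal TP)^{-1}|r_*\rangle$. By (12) and (13), $\|\xi\|\le C$. The conjugated form of (12) gives $\|e^{k\ell}\xi\|\le CNe^{kr_*}$, and therefore

$$(z-\mathcal T)\xi=|r_*\rangle+O(e^{-cN}).\tag{15}$$

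For the rest of this proof, $a$ and $y$ refer to $\xi$.

A weak limit $Y(d)$ of $y(r_*+d)$ is bounded and solves $Y-\tau*Y=\delta_{d,0}$, with $\tau$ taken at $\rho_*$. It cannot be $O(e^{(\kappa(\rho_*)+\delta)d})$ as $d\to-\infty$. If it were, multiplying the equation by $e^{-\kappa(\rho_*)d}$ and summing would give $0=1$.

Fix $0<\sigma<\rho_*$, take $\delta$ small depending on $\sigma$, and let $r_N$ maximize $a(r)e^{-N\Psi_\sigma(r/N)}$. The property of $Y$ just proved, together with $a\le C$, gives $r_*-r_N\to+\infty$. The residual thus vanishes near $r_N$, and Lemma 3 yields

$$r_N\le(\sigma+o(1))N,\qquad a(r_N)\ge e^{-N[W(\rho_*)+\delta]}.$$

By Lemma 2(i) with $j=4$, we have $|\langle+|\mathcal G_{r_N}^\dagger|\xi\rangle|=(1+o(1))a(r_N)$.

We now replace $|+\rangle$ by $u$. Since $\kappa$ is strictly decreasing on $[0,\rho_c]$, for small $\delta$ we have $\kappa(\sigma+\rho)+\delta\le(1-2\delta)\kappa(\rho)$ on $[0,\rho_1]$. Hence

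$$a(r_N+d)\le a(r_N)e^{(1-2\delta)NW(s/N)}\qquad(|d|\le s\le\rho_1N).$$

The vector $\mathcal G_{r_N}P_su$ is supported on $|\ell-r_N|\le s$. By Lemma 1(4), the terms with $s\ge1$ contribute at most

$$Ca(r_N)\sum_{s\ge1}(s+1)^2\|P_su\|\,e^{(1-2\delta)NW(s/N)}.$$

Each term of the sum tends to zero, and by (13) is at most $(s+1)^2e^{-\delta\kappa(\rho_1)s}$. So this contribution is $o(a(r_N))$, and

$$|\langle\mathcal G_{r_N}u|\xi\rangle|\ge\tfrac12e^{-N[W(\rho_*)+\delta]}.\tag{16}$$

*Step 3: comparison.* From (15), $z[\xi]\le\mathcal T[\xi]+[\,|r_*\rangle]+O(e^{-cN})$. Taking the scalar product with $u_+$ gives

$$\langle u_+|[\xi]\rangle\le N\big\langle u_+\big|[\,|r_*\rangle]\big\rangle+O(e^{-cN}).$$

Moreover $[\,|r_*\rangle]\le N^{-1/2}\sum_n\tilde X_{n,r_*}[\,|+\rangle]$. Up to a sign, $\tilde X_{n,r_*}$ is $\Gamma_{n,r_*}$ followed by two operators $U^\dagger\sigma^3U$. So Lemma 1(4) gives $\|P_s\tilde X_{n,r_*}|+\rangle\|\le Ce^{-k|s-r_*|}$ for every $k<\kappa_0$. Combining these bounds with (14),

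$$|\langle\mathcal G_{r_N}u|\xi\rangle|\le CN^2e^{Cr_N}\Big(\sum_se^{-k|s-r_*|}\|P_su\|+e^{-cN}\Big).$$

Take $\rho_*$ so small that $W(\rho_*)<c$. Compare with (16), and let $\delta\to0$ and then $\sigma\to0$. The last sum must be at least $e^{-NW(\rho_*)-o(N)}$.

Finally choose $k>W(\rho_*)/\rho_*$. By (13), only terms with $s/N\to\rho_*$ can be this large. So (13) is sharp at $\rho_*$. ∎

## 4. Resonances and the cut

### 4.1 Exact form of the golden rule

Fix $x_0>x_c$, and fix $\rho_*$ as in Lemma 6. Take $0<\epsilon<\min\{W(\rho_*),W_c\}/4$. Let $Q(x)$ be the rank-one spectral projector of $P\mathcal TP$ for $\mu(x)$. Then

$$\mathcal T=\mu Q+\mathcal T_\perp+R+R^*,\qquad \mathcal T_\perp=(1-Q)\mathcal T(1-Q),$$

where $R=(1-P)\mathcal TQ$ and $R^*(x)=R(\bar x)^\dagger$. By (13) we can choose $\rho_1$ near $\rho_c$, and a disc about $x_0$, on which

$$\|R\|\le\eta:=e^{-N(W_c-\epsilon)}.$$

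Put $D(x)=\mathcal T_\perp-\mu$. This family is analytic, uniformly bounded, and Hermitian for real $x$. We call the real points where $D$ is not invertible *resonances*, and denote their set by $Z$.

Lemma 1 and Cauchy's formula give $D=\mathcal T^0-|+\rangle\langle+|-1+o(1)$ and $D'=(\ell/N)\mathcal T^0+o(1)$. If $x$ is real and $D\psi\to0$ for unit vectors $\psi$, then (6) gives $\langle\psi|D'\psi\rangle\ge x_c/x-o(1)$. Hence, for real $x$ and unit $\psi$,

$$\|D\psi\|\le c\quad\Longrightarrow\quad\langle\psi|D'\psi\rangle\ge c.\tag{17}$$

So the eigenvalues of $D$ near zero move upward with speed at least $c$. The number of resonances is then bounded by the number of eigenvalues of $\mathcal T_\perp$ above $1/2$ at the right end of the interval. This is at most $N^C$, by Lemma 1(2) and the polynomial count of states with boundedly many kinks.

For complex $x$ we have

$$\operatorname{Im}\langle\psi|D(x)\psi\rangle=\operatorname{Im}x\,\langle\psi|D'(\operatorname{Re}x)\psi\rangle+O(|\operatorname{Im}x|^2).$$

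With (17) this gives $\|D^{-1}\|\le C/|\operatorname{Im}x|$. Combining it with the bound on the speed, we obtain on a smaller disc

$$\|D(x)^{-1}\|\le C/d_Z(x),\qquad d_Z(x)=\min\{1,\operatorname{dist}(x,Z)\}.\tag{18}$$

Thus $D^{-1}$ has only simple real poles. Its residue at $x_j\in Z$ is $\Pi_j(\Pi_jD'\Pi_j)^{-1}\Pi_j$, where $\Pi_j$ projects on $\ker D(x_j)$. By (17) this residue lies between $c\Pi_j$ and $C\Pi_j$.

Where $d_Z\ge C\eta$, the bound (18) shows that $\mathcal T$ has a simple analytic eigenvalue close to $\mu$. It continues the eigenvalue of Section 2.2. The Schur complement equation $\lambda=\mu+\operatorname{tr}R^*(\lambda-\mathcal T_\perp)^{-1}R$ gives

$$\lambda=\mu-\operatorname{tr}(R^*D^{-1}R)+O(\eta^4/d_Z^3).\tag{19}$$

Cover $[x',x'']$ by finitely many such discs, taking $\epsilon$ and the radii small compared with $\varepsilon$. Let $E_N$ be the $N^{-C'}$-neighborhood of their resonances, with $C'$ large. With (8), this proves Theorem 1(b).

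Consider a contour inside one disc that crosses the real axis vertically outside $E_N$. Equations (7) and (19) give

$$\frac i2\oint F_N\,dH=\frac{\pi}{2\beta^2MN^2}\sum_jw_j+O(N^C\eta^4),\tag{20}$$

where the sum runs over the enclosed resonances and

$$c\|\Pi_jR\|^2\le w_j\le C\eta^2 .$$

All the weights $w_j$ have the same sign, so they cannot cancel.

### 4.2 Tunneling amplitude

Let $x_j\to x_0$ be resonances, let $v\in\ker D(x_j)$ be unit vectors, and put $V=\langle u|\mathcal T|v\rangle=\langle Ru|v\rangle$.

**Lemma 7.** *If $x_0<2x_c$, then for every such sequence*

$$|V|=e^{-NW_c+o(N)}.\tag{21}$$

*For arbitrary $x_0>x_c$, there is a sequence for which (21) holds.*

*Proof.* We first choose the sequence for arbitrary $x_0$. Let $\varphi$ be the normalized sum of the states $|r\rangle$ with $|r-\rho_cN|\le\sqrt N$. By Lemma 1 and (18), for non-real $x$,

$$\langle\varphi|D(x)^{-1}\varphi\rangle\to\big(e^{(x-x_0)\rho_c}-1\big)^{-1}.$$

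Multiply by $\zeta^2-(x-x_0)^2$ and integrate over a small circle $|x-x_0|=\zeta$. On the circle this factor has modulus $2\zeta|\operatorname{Im}x|$, so (18) allows passage to the limit. The limiting integral is nonzero. Hence

$$\sum_{|x_j-x_0|<\zeta}\|\Pi_j\varphi\|^2\ge c.$$

Let $\zeta\to0$ slowly. Since there are at most $N^C$ resonances, we obtain $x_j\to x_0$ and $v$ with $|\langle\varphi|v\rangle|\ge N^{-C}$.

In either case of the lemma, put $v'=v-\gamma u$, where $\gamma=\langle+|v\rangle/\langle+|u\rangle=o(1)$. Then $\langle+|v'\rangle=0$ and

$$(\mathcal T-\mu)v'=Vu-\gamma Ru,$$

which has norm at most $2\eta$. The vector $u$ vanishes near $\ell=\rho_cN$. So Lemma 5 applies to $v'$ at $\rho_*$, with $\alpha=W_c-2\epsilon$. Lemma 6 applies to $u$ at the same point.

We express $V$ as a flux, as in the theory of double wells [20]. Let $\chi$ project on $\ell\le r_*$. Since $\chi R=0$,

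$$\langle u|(\chi\mathcal T-\mathcal T\chi)|v'\rangle=V\|\chi u\|^2=V(1+o(1)).$$

The left side contains only blocks of $\mathcal T$ that connect the two sides of $r_*$. Divide it by $\langle u|r_*\rangle\langle r_*|v'\rangle$. As $r_*$ is a $k$-point of both vectors, dominated convergence applies. By Lemma 2(i) and (11), the limit is

$$2\sum_{m\ge1}m\,\tau(m)\sinh[\kappa(\rho_*)m]=-2\,\frac{d\omega(ik)}{dk}\Big|_{k=\kappa(\rho_*)}>0 .$$

Therefore $|V|=e^{-NW(\rho_*)}\,e^{N[W(\rho_*)-W_c]}\,e^{o(N)}$, which is (21). ∎

*Proof of Theorem 1(c).* The integral is real by conjugation symmetry. Divide the rectangle by vertical lines outside $E_N$, and deform each piece into one of the discs.

Since $W_c$ decreases with $x_0$, equations (8) and (20) give the upper bound in (3).

For the lower bound, pick a disc whose center lies slightly to the left of $x_+$, and let one piece surround that center. By Lemma 7 it contains a resonance with $w_j\ge c|V|^2=e^{-2NW_c+o(N)}$. All other weights are nonnegative, and the remainders $O(N^C\eta^4)$ are exponentially smaller. This proves (3). ∎

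### 4.3 Branch points

We now prove Theorem 2, so let $x_0<2x_c$. The choices made above are locally uniform in $x_0$. After shrinking the disc, Lemma 7 therefore applies to resonances converging to any of its real points.

*Resonances are isolated.* Suppose that $D(x_j)$ had two eigenvalues, counted with multiplicity, of modulus at most $e^{-\epsilon N}$. For every unit vector $v$ in the span of their eigenvectors, $v'=v-\gamma u$ would satisfy Lemma 5 with $\alpha=\epsilon/2$. Thus $\langle r|v'\rangle\ne0$ at $r=\lfloor\rho N\rfloor$, for a fixed $\rho$ close to $\rho_c$. But one linear condition can always be satisfied in a two-dimensional space.

So $\ker D(x_j)$ is one-dimensional, and the rest of the spectrum of $D(x_j)$ is at distance at least $e^{-\epsilon N}$ from zero. Distinct resonances are therefore at least $ce^{-\epsilon N}$ apart.

*Two-level reduction.* Outside the discs $|x-x_j|\le N\eta$, the eigenvalue is analytic by Section 4.1. Inside such a disc, $\mathcal T(x)$ differs by $O(N\eta)$ from $(\mu Q+\mathcal T_\perp)(x_j)$. The latter has an isolated double eigenvalue with eigenvectors $u$ and $v$.

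By degenerate perturbation theory [21], the two nearby eigenvalues of $\mathcal T(x)$ are those of an analytic $2\times2$ matrix. This matrix is the compression of $\mathcal T(x)$ to the span of $u$ and $v$, up to an error $O(N^2\eta^2e^{\epsilon N})$. By (21) the error is $o(|V|)$.

In this basis $\mathcal T'$ equals $\operatorname{diag}(0,s_j)+o(1)$, with $c\le s_j\le C$. The squared difference of the two eigenvalues is therefore

$$s_j^2(x-x_j)^2+4|V|^2+o\big(|x-x_j|^2+|V|^2\big).$$

By Rouché's theorem it has exactly two zeros. They are simple, mutually conjugate, and located at $x_j\pm2i|V|/s_j+o(|V|)$. The minimal gap on the real axis is $2|V|(1+o(1))$. With (8) and (21), this proves (4).

*Counting.* The number of resonances in an interval equals the increase in the number of positive eigenvalues of $D$. On states with at least four kinks, $\|\mathcal T^0\|\le e^{x-2x_c}<1$. On two-kink states, Lemma 1(3) gives, for each fixed $t$,

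$$N^{-1}\operatorname{tr}(\mathcal T^0)^t\to\int_0^1d\rho\int_0^\pi\frac{d\theta}\pi\,e^{t[x\rho-2\omega(\theta)]}.$$

These moments determine the limiting eigenvalue distribution, which has no atom at 1. The operator $\mathcal T_\perp$ differs from $e^{x\ell/2N}e^{-\mathcal H}e^{x\ell/2N}$ by a rank-one term and a term of norm $o(1)$. Hence $D$ has $N\nu(x)+o(N)$ positive eigenvalues. ∎

## 5. Discussion

Equation (20) replaces the golden-rule formula of [8]. No level width has to be introduced, because the contour integral itself sums over the discrete droplet levels. The amplitude $V$ is a matrix element of the full transfer matrix, with all multi-kink processes included. Lemma 7 shows that these processes neither enhance nor cancel the tunneling at exponential order. The Wulff construction is not used in the proof: the constant $A$ comes from the spectrum (2) alone.

Theorem 2 makes precise the picture proposed by Privman and Schulman [6]. It also accounts for the lattice oscillations. Differentiating (5) gives the mean spacing of the branch-point pairs,

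$$\Delta h^{-1}=\frac{2\pi M}{f(\theta_x)},$$

where $2\omega(\theta_x)=x$ for $x<2\omega(\pi)$, and $\theta_x=\pi$ otherwise.

For $2\omega(\pi)<x<2x_c$ this equals $2\pi M/f(\pi)$, the period found perturbatively in [8]. Since $\omega(0)=2(K_2-K_1^*)$ and $\omega(\pi)=2(K_2+K_1^*)$, that range is nonempty exactly when $K_2>3K_1^*$. This includes the couplings $K_1=K_2=1$ at which oscillations were seen in [7]. For smaller $x$ the formula gives the finite-width modification of the period.

Two questions are not settled here. Our estimates have accuracy $e^{o(1/|H|)}$, so they do not determine the prefactor in (1). Also, although $N|H|$ may be arbitrarily large in Theorem 1, we make no claim about the limit $N\to\infty$ at fixed $H$.

## Appendix. Fermionization

We prove Lemma 1, starting from the zero-field diagonalization of [22].

**Majorana operators.** Let

$$\gamma_{2n-1}=\Big(\prod_{m<n}\sigma^1_m\Big)\sigma_n^3,\qquad \gamma_{2n}=\Big(\prod_{m<n}\sigma^1_m\Big)\sigma_n^2,\qquad \mathcal C=\prod_n\sigma_n^1 .$$

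In the sector $\mathcal C=\pm1$, extend the index by $\gamma_{j+2N}=\mp\gamma_j$. The operators $e_j=i\gamma_j\gamma_{j+1}$ then satisfy $e_{2n-1}=\sigma_n^1$ and $e_{2n}=\sigma^3_n\sigma_{n+1}^3$ for all integers $n$. For $j<l$,

$$\gamma_j\gamma_l=(-i)^{l-j}e_j\cdots e_{l-1}.\tag{22}$$

Every bilinear is thus a string of Pauli matrices, the same in both sectors.

Put $p_n=\gamma_{2n}$, $q_n=\gamma_{2n+1}$ and $b_n=(p_n-iq_n)/2$. Then $b_n^\dagger b_n$ counts the kink on the bond $(n,n+1)$, and $\Gamma_{n,r}=\pm p_np_{n+r}$.

**Diagonalization.** Up to a scalar factor, $\hat T_2$ and $\hat T_1$ are exponentials of forms $\sum_{n=1}^N\sum_{m\in\mathbb Z}t(m)\,ip_nq_{n-m}$. Their symbols $\sum t(m)e^{im\theta}$ are $K_2$ and $-K_1^*e^{i\theta}$. Multiplying the $2\times2$ blocks for the momenta $\pm\theta$ shows that $\hat T_0$ has the same form, with symbol $\frac12\omega e^{i\phi}$, where

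$$e^{i\phi}\sinh\omega=\sinh2K_2\cosh^2K_1^*\,(1-z_1e^{i\theta})(1-z_2e^{-i\theta})$$

and $z_2=\tanh K_1^*\tanh K_2$. Since $z_2<z_1<1$, the angle $\phi(\theta)$ is odd, periodic and analytic in $|\operatorname{Im}\theta|<\kappa_0$.

Take $U=e^G$ with $G=\sum_{n=1}^N\sum_{m\in\mathbb Z}G_mq_nq_{n+m}$. The real odd coefficients $G_m$ are proportional to the Fourier coefficients of $i\phi$, normalized so that $U$ removes the phase $e^{i\phi}$. Then $U$ commutes with every $p_np_m$, and

$$U^\dagger\hat T_0U=\Lambda_Ne^{-\mathcal H+\mathcal E},\qquad \mathcal H=\sum_{n=1}^N\sum_{m\in\mathbb Z}\hat\omega(m)\,b^\dagger_{n+m}b_n\ge\omega(0)\mathcal N .$$

Here $\hat\omega(m)$ are the Fourier coefficients of $\omega$, and $\mathcal E=\frac N2\sum_{j\ne0}\hat\omega(jN)(-\mathcal C)^j$. Analyticity of $\omega$ gives $\|\mathcal E\|_k\to0$ for $k<\kappa_0$.

**Part 3.** Since $\sigma^1_{n+1}=(b_{n+1}+b^\dagger_{n+1})(b_n-b_n^\dagger)$, we have $|r\rangle=N^{-1/2}\sum_nb_n^\dagger b^\dagger_{n+r}|+\rangle$. The right side is odd and $2N$-periodic in $r$, and $\mathcal H|r\rangle=2\sum_m\hat\omega(m)|r+m\rangle$.

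**Part 2.** In the identity

$$\omega=\int_0^{2\pi}\frac{d\theta'}{2\pi}\ln(2\cosh\omega-2\cos\theta'),$$

substitute (2) and expand in powers of $\cos\theta$. This shows that $\hat\omega(m)\le0$ for $m\ne0$.

By (22), $b_{n+m}^\dagger b_n$ changes $\ell$ by at most $|m|$. So on $j$-kink states, the Hermitian part of $e^{k\ell}\mathcal He^{-k\ell}$ differs from $\mathcal H$ by a matrix whose absolute row sums are at most

$$j\sum_{m\ne0}|\hat\omega(m)|(\cosh km-1)=j[\omega(0)-\omega(ik)].$$

That Hermitian part is therefore at least $j\omega(ik)$, which proves part 2. Applying part 2 with a larger $k$ gives $\|e^{-\mathcal H}\|_k\le C$.

**Part 4.** The bound on $\mathcal G_r$ is the standard estimate $\|\mathcal G_r\psi\|\le C\|(\mathcal N+1)\psi\|$ for a fermionic quadratic form with bounded Hilbert–Schmidt norm, combined with $\mathcal N\le2\ell$.

Next write $\sigma_n^3G\sigma_n^3=G-G^{(n)}$, where $G^{(n)}$ is twice the sum of the terms that flip spin $n$. Then

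$$s_n:=U^\dagger\sigma^3_nU=\sigma_n^3\,e^{-(G-G^{(n)})}e^G.$$

This is $\sigma_n^3$ times the ordered exponential of $e^{-tG}G^{(n)}e^{tG}$ over $0\le t\le1$.

In each term of $G^{(n)}$, the two indices can be shifted by a common multiple of $N$ so that $n$ lies between them. Conjugation by $e^{tG}$ convolves each $q$ with a kernel of symbol $e^{\pm it\phi}$. Hence, for every $k<\kappa_0$,

$$e^{-tG}G^{(n)}e^{tG}=\sum_{l,m}C_{lm}q_lq_m,\qquad \sum_{l,m}|C_{lm}|e^{k(|l-n|+|m-n|)}\le C .$$

The Dyson series and (22) now give an expansion in Pauli strings $O$,

$$s_n=\sum_OC_OO,\qquad\sum_O|C_O|e^{k|O|}\le C,\tag{23}$$

where $|O|$ is the length of an arc containing $n$ and the support of $O$. Since $O$ changes $\ell$ by at most $|O|$, we obtain $\|s_n\|_k\le C$.

**Part 1.** With $L=\frac12\big(1-\frac1{MN}\sum_ns_n\big)$ we have

$$\mathcal T=e^{xL/2}e^{-\mathcal H+\mathcal E}e^{xL/2}.$$

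So $\|\mathcal T\|_k\le C$ for all $k<\kappa_0$. By interpolation it suffices to prove $\mathcal T-\mathcal T^0\to0$ in the ordinary operator norm.

The Perron vector of $\hat T_0$ is $U(|+\rangle+|-\rangle)/\sqrt2$. By (23), the row correlation on the cylinder at distance $n\le N/2$ equals $\langle+|s_0|+\rangle^2+O(e^{-cn})$. As $N\to\infty$ and then $n\to\infty$, this correlation tends to $M^2$ [22, 23]. Replacing $U$ by $U\mathcal C$ if necessary, we get $\langle\pm|s_n|\pm\rangle\to\pm M$.

Truncate (23) to $|O|\le m$. Subtract from the result its $|+\rangle$-expectation times $\sigma_n^3$, and call the difference $O_n$. Let $Q_n$ project on configurations that are constant within distance $m$ of $n$. Then $Q_nO_nQ_n=0$, so

$$O_n=O_n(1-Q_n)+(1-Q_n)O_nQ_n .$$

For a unit vector $\psi$ with at most $j$ kinks, the Cauchy–Schwarz inequality gives $\sum_n\|(1-Q_n)\psi\|\le C\sqrt{Nmj}$. Apply this to the first term directly. Apply it to the second by duality, noting that $O_n$ creates at most $2m$ kinks. It follows that $\sum_nO_n=O(\sqrt N)$ on states with $\mathcal N\le j$.

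Letting $N\to\infty$ and then $m\to\infty$, we find that $L-\ell/N\to0$ on these states. By Duhamel's formula, the same holds for $e^{xL/2}-e^{x\ell/2N}$ and for its adjoint. Finally, $\|e^{-\mathcal H}\|\le e^{-j\omega(0)}$ on $\mathcal N>j$, and $\|[\ell/N,e^{-\mathcal H}]\|=O(1/N)$. Letting $j\to\infty$ gives $\|\mathcal T-\mathcal T^0\|\to0$. ∎

## References

1. A. F. Andreev, Sov. Phys. JETP **18**, 1415 (1964).
2. M. E. Fisher, Physics **3**, 255 (1967).
3. J. S. Langer, Ann. Phys. **41**, 108 (1967).
4. N. J. Günther, D. A. Nicole and D. J. Wallace, J. Phys. A **13**, 1755 (1980).
5. C. M. Newman and L. S. Schulman, J. Math. Phys. **18**, 23 (1977).
6. V. Privman and L. S. Schulman, J. Stat. Phys. **29**, 205 (1982).
7. C. C. A. Günther, P. A. Rikvold and M. A. Novotny, Phys. Rev. Lett. **71**, 3898 (1993); Physica A **212**, 194 (1994).
8. S. B. Rutkevich, *Analytic verification of the droplet picture in the two-dimensional Ising model*, arXiv:cond-mat/0008033; see also arXiv:cond-mat/9904059.
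9. M. B. Voloshin, Yad. Fiz. **42**, 1017 (1985).
10. P. Fonseca and A. Zamolodchikov, J. Stat. Phys. **110**, 527 (2003).
11. G. Lagnese, F. M. Surace, M. Kormos and P. Calabrese, arXiv:2107.10176.
12. C. Johansen, A. Recati, I. Carusotto and A. Biella, arXiv:2508.13780.
13. B. Yu, R. Zhou and H. Su, arXiv:2608.11339.
14. S. N. Isakov, Commun. Math. Phys. **95**, 427 (1984).
15. S. Friedli and C.-E. Pfister, Commun. Math. Phys. **245**, 69 (2004).
16. R. H. Schonmann and S. B. Shlosman, Commun. Math. Phys. **194**, 389 (1998).
17. R. Luo and J. Tian, arXiv:2611.08033.
18. J. M. Combes and L. Thomas, Commun. Math. Phys. **34**, 251 (1973).
19. S. Agmon, *Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations* (Princeton University Press, 1982).
20. C. Herring, Rev. Mod. Phys. **34**, 631 (1962); B. Helffer and J. Sjöstrand, Commun. Partial Differ. Equ. **9**, 337 (1984).
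21. T. Kato, *Perturbation Theory for Linear Operators* (Springer, 1966), Chapter II.
22. B. Kaufman, Phys. Rev. **76**, 1232 (1949); T. D. Schultz, D. C. Mattis and E. H. Lieb, Rev. Mod. Phys. **36**, 856 (1964).
23. G. Benettin, G. Gallavotti, G. Jona-Lasinio and A. L. Stella, Commun. Math. Phys. **30**, 45 (1973).
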